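\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Fo}{{F_\bullet}}
\newcommand{\Eo}{{E_\bullet}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\cInd}{\mathrm{cInd}}
\newcommand{\Jord}{\mathrm{Jord}}
\newcommand{\Av}{\mathrm{Av}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\leg}[1]{\left(\tfrac{#1}{k}\right)}
\newcommand{\bk}{\tilde{\boldsymbol\kappa}}
\newcommand{\bl}{\tilde{\boldsymbol\lambda}}
\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathbf f}

\title{Endoscopic liftings of supercuspidal representations\\ for classical groups in odd residual characteristic}
\author{Claude}
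\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an orthogonal, symplectic or unitary group over a $p$-adic field, with $p$ odd. We determine the endoscopic lift of every supercuspidal representation $\pi$ of $G$ from its inducing type, with no ambiguity by unramified twists and no hypothesis on depth or ramification. The reducibility points of $\pi$ equal those of depth zero representations of the centralizer of its stratum, after a twist by explicit tame characters. In depth zero they are given by character sums in finite classical groups. This extends Tam's theorem on epipelagic representations and removes the ambiguity left by Blondel--Henniart--Stevens. For epipelagic representations, and for their analogues of any depth, we obtain a closed formula in terms of the characteristic polynomial of the stratum.
\end{abstract}

\tableofcontents

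\section{Introduction}

The local Langlands correspondence attaches a parameter to each irreducible representation $\pi$ of a $p$-adic classical group $G$. Through the standard representation of the dual group, of dimension $\hat N$, this is also the parameter of a representation of $\GL_{\hat N}(F)$, the {\bf endoscopic lift} of $\pi$. When $p$ is odd, the supercuspidal representations of both kinds of groups are induced from explicit types \cite{BK,St2}. One would like to read the types occurring in the lift from the type of $\pi$.

Tam \cite[Theorem 1.1]{T} has done this when $\pi$ is epipelagic. In this paper we do it for every supercuspidal $\pi$.

\subsubsection*{The methodology}

Let $G$ be the full isometry group of an $\epsilon$-Hermitian space $(V,h)$ of dimension $N$, relative to an extension $F/\Fo$ of degree at most $2$. It need not be quasi-split. For a self-dual supercuspidal representation $\tilde\pi$ of a general linear group over $F$, let $s(\tilde\pi,\pi)\ge0$ be the real point at which the normalized induced representation
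$$I(s,\tilde\pi,\pi)=\tilde\pi|\det|^s\rtimes\pi$$
reduces. By M{\oe}glin's theory, the parameter of the lift is $\bigoplus\varphi_{\tilde\pi}\otimes\mathrm{St}_a$, summed over
$$\Jord(\pi)=\{(\tilde\pi,a):a\in\mathbb Z_{\ge1},\ 2s(\tilde\pi,\pi)-1-a\in2\mathbb Z_{\ge0}\}.$$
We therefore have to compute reducibility points.

A cuspidal type $\lambda=\kappa\otimes\tau$ contained in $\pi$ is built from a skew element $\beta=\bigoplus_{i\in I}\beta_i$ and an orthogonal decomposition $V=\bigoplus_{i\in I}V_i$. Each $E_i=F[\beta_i]$ is a field. One index $o$ has $\beta_o=0$, and we allow $V_o=0$. On $V_i$ we have $h=\tr_{E_i/F}\circ h_i$, and the centralizer of $\beta$ is the product of the isometry groups $G_i$ of the forms $h_i$. We take $\kappa$ to be the beta-extension whose determinant has $p$-power order. Then
$$\tau=\bigotimes_{i\in I}\tau_{i,y}\otimes\tau_{i,z},$$
where $\tau_{i,w}$ is a cuspidal representation of a finite classical group $\mathsf G_{i,w}$. This is the isometry group of the reduction $\mathsf h_w$ of $a_w^{-1}h_i$, for scalars $a_y$ and $a_z=\varpi a_y$ fixed in Section \ref{types}.

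\subsubsection*{The main results}

Fix $i\in I$ and write $E=E_i$. Let $\Eo$ be the fixed field of its involution and $k$ its residue field. Let $P_\beta$ be the characteristic polynomial of $\beta$ on $V$, and put
$$n=\dim_EV_i,\qquad m=N-n,\qquad \mathfrak D=\frac{\det h_i}{\det h}\cdot\left.\frac{P_\beta(T)}{(T-\beta_i)^n}\right|_{T=\beta_i}.$$
If $E\ne\Eo$, let $\chi_E$ be the quadratic character of $\Eo^\times$ attached to $E$, and $\mathfrak n_E$ the Weil index of the norm form (Section \ref{notation}). The stratum also determines two integers $m_y,m_z$ and a sign $\nu$, defined by lattice indices in (\ref{mw}) and (\ref{nu}).

Define a tamely ramified character $\mu$ of $E^\times$ in four cases.
\begin{itemize}
\item[(U)] If $E/\Eo$ is unramified quadratic, then $\mu$ is unramified and $\mu(\varpi)=(-1)^m\nu$.
\item[(R)] If $E/\Eo$ is ramified quadratic, then $\mu|_{\Eo^\times}=\chi_E^m$ and
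$$\mu(c)=\mathfrak n_E^m\,\chi_E\big((-2\epsilon ca_y)^m\,\mathfrak D\big)\qquad\text{when }\bar c=-c.$$
\item[(S)] If $G$ is symplectic and $i=o$, then $\mu$ is the Hilbert symbol $\big(\,\cdot\,,(-1)^{m/2}\det(\beta|V_o^\perp)\big)_F$.
\item[(O)] If $G$ is orthogonal and $i=o$, then $\mu=1$.
\end{itemize}
Define also a character $\xi_w$ of $\mathsf G_{i,w}$, of order at most $2$.
\begin{itemize}
\item If $\mathsf G_{i,w}$ is symplectic, then $\xi_w=1$.
\item If it is unitary, then $\xi_w=(\xi\circ\det)^{m_w}$, where $\xi$ is the quadratic character of the norm-one subgroup of $k^\times$.
\item If it is orthogonal, then $m_w$ is even, and on the reflection $R_v$ in a vector $v$,
$$\xi_w(R_v)=\leg{-1}^{m_w/2}\leg{-2\epsilon\,\mathsf h_w(v,v)}^m.$$
\end{itemize}

Put $\tau^0_w=\tau_{i,w}\xi_w$. Let $\pi_i^0$ be the depth zero supercuspidal representation of $G_i$ induced from $\tau_y^0\otimes\tau_z^0$. For a depth zero supercuspidal representation $\tilde\pi^0=\cInd_{E^\times\GL_d(\mathfrak o_E)}^{\GL_d(E)}\tilde\tau$, put
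$$\mathcal L_i(\tilde\pi^0)=\cInd\,\bl,\qquad \bl=\bk\otimes\tilde\tau\otimes(\mu\circ{\det}_E).$$
This is a supercuspidal representation of $\GL_{d[E:F]}(F)$. Here $\bk$ is the self-dual beta-extension attached to $2\beta_i$ whose determinant has $p$-power order (Section \ref{GL}).

\begin{thm}\label{main}
Let $p$ be odd, and let $\pi$ be any supercuspidal representation of $G$.
\begin{enumerate}
\item[(i)] For every $i\in I$ and every self-dual depth zero supercuspidal representation $\tilde\pi^0$ of $\GL_d(E_i)$,
$$s(\mathcal L_i(\tilde\pi^0),\pi)=s(\tilde\pi^0,\pi_i^0).$$
The common value is given by the finite formula of Proposition \ref{points}.
\item[(ii)] The endoscopic lift of $\pi$ is determined by
$$\Jord(\pi)=\bigsqcup_{i\in I}\big\{(\mathcal L_i(\tilde\pi^0),a):(\tilde\pi^0,a)\in\Jord(\pi_i^0)\big\}.$$
\end{enumerate}
\end{thm}

The theorem also covers $\mathrm{SO}(V)$, since the constituents of $\pi|_{\mathrm{SO}(V)}$ have the same Jordan set as $\pi$.

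The answer is simplest for the blocks that occur in epipelagic representations. Let $\omega_i\in G$ act by $-1$ on $V_i$ and by $1$ on $V_i^\perp$.

\begin{thm}\label{toral}
Suppose that $i$ is in case (R) and $\dim_EV_i=1$, say $h_i(x,x')=ax\bar x'$. Then $i$ contributes exactly one element $(\tilde\pi_i,1)$ to $\Jord(\pi)$. The representation $\tilde\pi_i$ is induced from the character $\bl_i$ which extends the simple character $\tilde\theta$ of Section \ref{GL}, equals $\chi_E^{N-1}$ on $\Eo^\times$, and satisfies
\begin{equation}\label{closed}
\bl_i(c)=\sgn\big(\tr\lambda(\omega_i)\big)\;\mathfrak n_E^{N-1}\;\chi_E\!\left(\frac{c^{N-1}a^N P_\beta'(\beta_i)}{\det h}\right)\qquad\text{when }\bar c=-c.
\end{equation}
If $\beta_i\neq0$, the value at $c=(2\beta_i)^{-1}$ is the root number $\varepsilon(\tfrac12,\tilde\pi_i,\psi)$.
\end{thm}

Nothing is assumed here about the depth of $\beta_i$, its number of jumps, the wild ramification of $E/F$, or the other blocks.

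\subsubsection*{Further details}

As in \cite{BB,BT,T}, we use covers \cite{BK2} and compare the eigenvalues of two Hecke operators $T_y$ and $T_z$ with the action of their product on a Jacquet module. Those papers evaluate the coefficients of the quadratic relations term by term, which is difficult for types of higher dimension with several levels.

We avoid these sums. Each $T_w$ factors into a depth zero operator and an operator $B_w$ on a Heisenberg representation. That representation has $p$-power dimension, so the sign we need can be recovered from $\det B_w$. In turn, $\det B_w$ is given by the determinant of a finite Fourier matrix. The contributions of all the levels combine into the Weil index of a single Hermitian form, whose discriminant is $\mathfrak D$.

We do not treat $p=2$, and we do not locate $\pi$ inside its L-packet. Part (i) of Theorem \ref{main} is purely local. Part (ii) also uses M{\oe}glin's theorem.

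\subsubsection*{Related literature}

For symplectic groups, Blondel--Henniart--Stevens \cite{BHS} determine $\Jord(\pi)$ for all supercuspidal $\pi$, up to an unramified twist in each block. Lust--Stevens \cite{LS} do the same in depth zero for all classical groups. The ambiguity is serious when the two self-dual twists have the same parity. Already for $\mathrm{Sp}_4$, it is not always resolved by the central character \cite{BHS2}.

Exact lifts were known for simple supercuspidals \cite{Oi1,BHS2} and epipelagic representations \cite{T}. They were also known for very cuspidal representations of unramified unitary groups \cite{T0}, and for strongly ramified representations of unitary groups with tame $E/F$ \cite{BT}.

For Yu's tame construction, Oi \cite{Oi2} compares Kaletha's toral L-packets with Arthur's. When $p$ does not divide the order of the Weyl group, Cotner--Feng \cite{CF} compute Fargues--Scholze parameters on inertia, and completely in several non-singular cases. Adler--Fintzen--Mishra--Ohara \cite{AFMO} reduce the Hecke algebras of tame types to depth zero, using the quadratic twist of \cite{FKS}. Our characters $\xi_w$ and $\mu$ play the role of that twist for possibly wild types.

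Several ingredients of the proof are borrowed. The normalization by determinants comes from \cite{BH,BHS,BT}, and the signature characters from \cite{Bl}. Moving a cover along a segment in the building follows \cite{KY}. The shape of $\mu$ is that of Kudla's splitting characters \cite{Ku}.

\subsection{Notations and conventions}\label{notation}

The field $\Fo$ is a finite extension of $\mathbb Q_p$, with $p$ odd. Forms are linear in the first variable. Supercuspidal representations are irreducible, and self-dual means conjugate-self-dual. We fix a character $\psi_\bullet$ of $\Fo$ of conductor $\mathfrak p_\Fo$ and put $\psi=\psi_\bullet\circ\tr_{F/\Fo}$. The number $\mathfrak n_E$ is the Weil index \cite{W} of $x\mapsto\psi_\bullet(\tr_{\Eo/\Fo}x\bar x)$ on $E$. It satisfies $\mathfrak n_E^2=\chi_E(-1)$.

We write $q=\#k$, and $\leg{\cdot}$ for the quadratic character of $k^\times$. For an odd square $Q$ we put $\iota(Q)=(-1)^{(\sqrt Q-1)/2}$, which is multiplicative in $Q$. For $x,x'\in\mathbb C^\times$, the notation $x\sim x'$ means that $x/x'$ is a root of unity of $p$-power order. Note that $x^p\sim x'^p$ implies $x\sim x'$. A representation is {\bf primary} if all values of its determinant are $\sim1$. The projector onto the invariants of a compact group $K$ is $\Av_K$. Lattice sequences and the valuation $\mathrm{val}$ are normalized so that a uniformizer of $F$ has valuation $1$.

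\section{Classical groups}

\subsection{Inducing types}\label{types}

Let $[\Lambda,0,\beta]$ be a skew semisimple stratum in $V$, with associated groups $H^1\subset J^1\subset J$ in $G$. Let $\theta$ be a semisimple character of $H^1$, and $\eta$ the irreducible representation of $J^1$ containing it \cite{St1,St2}. The $\beta_i$ have distinct minimal polynomials. We assume that $\prod G_i$ has compact center and that $\Lambda$ defines a maximal parahoric subgroup of it. Then $\Lambda_i=\Lambda\cap V_i$ jumps only in $\frac1{2e}\mathbb Z$, where $e=e_{E/F}$.

Choose a uniformizer $\varpi$ of $E$, with $\bar\varpi=-\varpi$ in case (R) and $\bar\varpi=\varpi$ otherwise. In cases (U) and (R), choose any $a_y\in E^\times$ with $\bar a_y=\epsilon a_y$. In cases (S) and (O), take $a_y=1$. Let $\mathfrak d$ be the different of $E/F$, and for $w\in\{y,z\}$ put
$$a_z=\varpi a_y,\qquad \epsilon_w=\epsilon\bar a_w/a_w,\qquad \mathfrak c=\mathfrak p_E^{-1}\mathfrak p_F\mathfrak d^{-1},\qquad t_w=\tfrac12(\mathrm{val}\,a_w-\mathrm{val}\,\mathfrak c).$$
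The form $a_w^{-1}h_i$ reduces to a non-degenerate $\epsilon_w$-Hermitian form $\mathsf h_w$ on $\mathsf V_w=\Lambda_i(t_w)/\Lambda_i(t_w+)$, with isometry group $\mathsf G_w=\mathsf G_{i,w}$. In case (R), $\mathsf G_y$ is orthogonal and $\mathsf G_z$ is symplectic. We have $J/J^1=\prod_i\mathsf G_{i,y}\times\mathsf G_{i,z}$.

The beta-extensions of $\eta$ are permuted simply transitively by the characters of $J/J^1$ trivial on unipotent elements \cite[Theorem 4.1]{St2}. These are the characters of order prime to $p$, while $\dim\eta$ is a power of $p$. Hence exactly one beta-extension $\kappa$ is primary.

A cuspidal type is $\lambda=\kappa\otimes\tau$, with $\tau$ irreducible and cuspidal. Every supercuspidal representation of the identity component of $G$ is compactly induced from a cuspidal type (\cite[Corollary 6.19, Theorem 7.14]{St2}, \cite{MS}). Induction from a subgroup of index $2$ is multiplicity-free on irreducible representations. So every supercuspidal representation $\pi$ of $G$ contains some $\lambda$ with multiplicity one, and this is all we use.

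\subsection{Lattices and compact subgroups}\label{lattices}

Fix $i$ and $d\geq1$. Let $\tilde V$ and $\tilde V'$ be totally isotropic $E$-spaces with bases $(\ee_\alpha)$ and $(\ff_\alpha)$, $1\le\alpha\le d$, such that $h_i(\ee_\alpha,\ff_{\alpha'})=\delta_{\alpha\alpha'}$. Put $W=\tilde V\oplus V\oplus\tilde V'$, extending $h$ by $\tr_{E/F}\circ h_i$ and $\beta$ by $\beta_i$. Let $\mathcal G$ be the isometry group of $W$. Let $P=MU$ be the stabilizer of $\tilde V$, with $M=\GL_F(\tilde V)\times G$ and opposite radical $U^-$.

Let $s_w\in\mathcal G$ be the identity on $V$ and the $E$-linear map
$$\ee_\alpha\mapsto a_w\ff_\alpha,\qquad \ff_\alpha\mapsto\epsilon\bar a_w^{-1}\ee_\alpha$$
on $V^\perp$. Then $s_w^2$ acts on $\tilde V$ by $\epsilon_w$. The element $\zeta=s_ys_z\in M$ acts on $\tilde V$ by the uniformizer $\epsilon a_z/\bar a_y$, which we also call $\zeta$. It equals $-\varpi$ in case (S) and $\varpi$ otherwise.

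For $t\in\mathbb Q$, extend $\Lambda$ to a self-dual lattice sequence $\Lambda_t$ in $W$ by giving $\ee_\alpha$ the valuation $t$ and $\ff_\alpha$ the valuation $-t-\mathrm{val}\,\mathfrak c$. Let $\mathfrak a_{t,r}$ be the resulting filtration of $\End_F(W)$. The stratum $[\Lambda_t,0,\beta]$ gives lattices $\mathfrak h^1_t\subset\mathfrak j^1_t\subset\mathfrak j_t$ in $\End_F(W)$ and groups $H^1_t\subset J^1_t\subset J_t$ in $\mathcal G$. Let $\theta_t$ be the transfer of $\theta$ (trivial on the null block), with Heisenberg representation $\eta_t$. We abbreviate the subscript $t_w$ to $w$. Note that $s_w\in J_w$.

We quote three standard facts from \cite[Chapter 3]{BK}, \cite[\S3]{St1} and \cite[\S5]{St2}. See \cite{MS,BHS,KSS} for the passage from $V$ to $W$.

\begin{itemize}
\item[(F1)] There are approximations $\beta=\gamma_0,\gamma_1,\dots$ preserving $\tilde V$, $V$ and $\tilde V'$, with centralizers $C_j$ and jumps $0=\ell_0<\ell_1<\cdots$, such that
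\begin{equation}\label{orders}
\mathfrak j_t=\sum_jC_j\cap\mathfrak a_{t,\ell_j/2},\qquad \mathfrak h_t^1=\sum_jC_j\cap\mathfrak a_{t,(\ell_j/2)+},\qquad\mathfrak j^1_t=\mathfrak j_t\cap\mathfrak a_{t,0+}.
\end{equation}
Changing $t$ only shifts the filtrations of the three summands, so the same $\gamma_j$ and $\ell_j$ serve for all $t$.

\item[(F2)] The groups $H_t^1$ and $J_t^1$ have Iwahori decompositions, and so does $J_t$ for $t_y<t<t_z$. Their intersections with $M$ are $\tilde H^1\times H^1$, $\tilde J^1\times J^1$ and $J_M=\tilde J\times J$, where the first factors are attached to $\beta_i$ on $\tilde V$. The character $\theta_t$ is trivial on $H_t^1\cap U^\pm$ and restricts to $\tilde\theta\otimes\theta$ on $M$. The images of $J_t^1\cap U$ and $J_t^1\cap U^-$ in the symplectic space $J_t^1/H_t^1$ are isotropic, dual to each other, and orthogonal to the image of $J^1_t\cap M$.

\item[(F3)] For $x,x'\in\mathfrak j^1_t$ we have $\theta_t([1+x,1+x'])=\psi(\tr\beta(xx'-x'x))$. Under the pairing on the right, the annihilator of $\mathfrak h_t^1$ in $\End_F(W)$ is $\mathfrak j_t^1+C_0$. The second assertion is the exact sequence \cite[(3.1.16)]{BK} in its semisimple form.
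\end{itemize}

Take $d=1$ and define
\begin{equation}\label{mw}
\mathsf X_w=\frac{\mathfrak j^1_w\cap\Hom_F(V,\tilde V)}{\mathfrak h^1_w\cap\Hom_F(V,\tilde V)},\qquad m_w=\dim_k\mathsf X_w.
\end{equation}
In case (U), let $\mathsf Y_w$ be the quotient $J^1/H^1$ attached to $\beta_i$ in the isometry group of the form $\tr_{E/F}(a_wx\bar x')$ on $E$. Put
\begin{equation}\label{nu}
\nu=\iota(\#\mathsf Y_y)\,\iota(\#\mathsf Y_z).
\end{equation}

Call $t\in(t_y,t_z)$ {\bf generic} if $J_t\cap U^\pm=H_t^1\cap U^\pm$. Increasing $t$ raises valuations in the Lie algebra of $U$ and lowers them in that of $U^-$. So (\ref{orders}) shows that all but finitely many $t$ are generic. It also shows that, for any $t$ and for $t_-<t<t_+$ close to $t$,
\begin{equation}\label{cross}
\begin{aligned}
J_{t_+}\cap U&=J_t\cap U,& J_{t_+}\cap U^-&=H_t^1\cap U^-,\\
J_{t_-}\cap U&=H^1_t\cap U,& J_{t_-}\cap U^-&=J_t\cap U^-.
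\end{aligned}
\end{equation}
Let $K_w\subset J_w$ be the group $J_t$ for generic $t$ close to $t_w$, and put $K_w^\pm=K_w\cap U^\pm$. Thus
$$K_y^+=J_y\cap U,\quad K_y^-=H_y^1\cap U^-,\quad K_z^+=H_z^1\cap U,\quad K_z^-=J_z\cap U^-.$$
Moreover $K_y^+\subset K_z^+$ and $K_z^-\subset K_y^-$. We need one more quoted fact.

\begin{itemize}
\item[(F4)] Let $\kappa_w$ be a beta-extension of $\eta_w$, and let $t$ be generic and close to $t_w$. The compatible beta-extension $\kappa_t$ of $\eta_t$ occurs in $\kappa_w|_{K_w}$ \cite[\S1.2]{Bl}. Its restriction to $J_M$ is a tensor product of beta-extensions \cite[Proposition 6.3]{St2}.
\end{itemize}

\subsection{Inducing types for general linear groups}\label{GL}

The character $\tilde\theta$ in (F2) is the square of the transfer of the $i$-th component of $\theta$. It is a maximal simple character attached to $2\beta_i$. Let $\tilde\eta$ be its Heisenberg representation and $\tilde\kappa$ the primary beta-extension to $\tilde J$. All three are invariant under conjugation by $s_y$.

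The primary extensions of $\tilde\kappa$ to $E^\times\tilde J$ form a torsor under the unramified characters of $p$-power order. Conjugation by $s_y$ inverts these characters. As $p$ is odd, exactly one primary extension $\bk$ is $s_y$-invariant. This defines $\mathcal L_i$. Since $\mu(x\bar x)=1$, the map $\mathcal L_i$ preserves self-duality.

The following lemma extends an observation made in \cite{BT} for strongly ramified unitary groups.

\begin{lem}\label{odd}
In case (R), the lattices $\mathfrak j^1_t$ and $\mathfrak h^1_t$ have the same intersection with $\End_F(\tilde V)$. In particular, $\bk$ is a character.
\end{lem}
\begin{proof}
We may take $\tilde V=E$ and $\beta_i\ne0$. Index the filtration $\mathfrak a_j$ of $\End_F(E)$ so that $\varpi$ has valuation $1$, and take adjoints for the form $\tr_{E/F}(a_yx\bar x')$. By (\ref{orders}), it suffices to show that every positive jump $\ell$ of $\beta_i$ is odd.

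Let $\gamma$ be the corresponding approximation, with centralizer $C$. We may choose $\gamma$ skew, and choose a tame corestriction $s_\gamma$ onto $C$ that commutes with adjoints \cite[\S3]{St1}. Then $\beta_i-\gamma\in\mathfrak a_{-\ell}$ and $k_0(\gamma)<-\ell$. The element $u=s_\gamma(\beta_i-\gamma)$ is skew, of valuation exactly $-\ell$ \cite[(2.4.1)]{BK}.

Let $c\in E^\times$ have valuation $j$. Then $[\gamma,c]=[\gamma-\beta_i,c]\in\mathfrak a_{j-\ell}$. Divide $c$ by the $j$-th power of a prime element of $C\cap\mathfrak a_0$ and use the definition of $k_0(\gamma)$. This gives $c=b+x$, with $b\in C\cap\mathfrak a_j$ and $x\in\mathfrak a_{j+1}$. Applying $s_\gamma$ to
$$0=[\beta_i,c]=[\gamma,x]+[\beta_i-\gamma,b]+[\beta_i-\gamma,x]$$
gives $[u,b]\in\mathfrak a_{j-\ell+1}$, and hence $[u,c]\in\mathfrak a_{j-\ell+1}$.

So $u$ acts on the graded ring $\bigoplus_j\mathfrak p_E^j/\mathfrak p_E^{j+1}$ as a module endomorphism. It is therefore multiplication by a non-zero skew element of degree $-\ell$. The involution acts by $(-1)^j$ in degree $j$, so $\ell$ is odd.
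\end{proof}

\section{Reducibility}

We use the following known results. They are recalled in \cite[\S\S1, 4]{LS}.
\begin{itemize}
\item[(R1)] (Harish-Chandra, Silberger) If $\tilde\pi$ is self-dual, then $I(s,\tilde\pi,\pi)$ reduces at exactly one real $s\geq0$. There is no exception, because we use full orthogonal groups.
\item[(R2)] (\cite{Mo,MR}) The set $\Jord(\pi)$ gives the parameter of $\pi$, and $\sum_{(\tilde\pi,a)\in\Jord(\pi)}a\dim\varphi_{\tilde\pi}=\hat N$.
\item[(R3)] (\cite{LS}) If $\pi$ has depth zero, the representations $\tilde\pi$ of depth zero already contribute $\hat N$ to this sum.
\end{itemize}

\subsection{Structures of Hecke algebras}\label{finite}

Put $U_y=U$ and $U_z=U^-$. Let $\overline{\mathcal G}_w$ be the isometry group of $\mathsf V_w\oplus\bigoplus_\alpha(k\ee_\alpha\oplus ka_w\ff_\alpha)$. It is a direct factor of $J_w/J_w^1$ and contains the image of $s_w$. It has a parabolic subgroup with Levi factor $\mathsf M=\GL_d(k)\times\mathsf G_w$, whose radical $\mathsf U$ is the image of $J_w\cap U_w$. The formulas of the introduction define $\xi_w$ on all of $\overline{\mathcal G}_w$.

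Let $\sigma$ be an irreducible cuspidal representation of $\mathsf M$, and let $A$ be a unitary operator such that
\begin{equation}\label{A}
A\sigma(g)A^{-1}=\sigma(s_wgs_w^{-1}),\qquad A^2=\sigma(s_w^2).
\end{equation}
For a representation $\Sigma$ of $\overline{\mathcal G}_w$, define an operator on $\Hom_{\mathsf M}(\sigma,\Sigma^{\mathsf U})$ by
$$\mathsf Tf=(\#\mathsf U)^{1/2}\Av_{\mathsf U}\,s_wfA^{-1}.$$
It satisfies the usual quadratic relation \cite{HL}:
\begin{equation}\label{quad}
\mathsf T^2=b\mathsf T+1,\qquad bA=(\#\mathsf U)^{-1/2}\sum_u\sigma(g_u).
\end{equation}
The sum is over those $u\in\mathsf U$ for which $s_wus_w\in\mathsf Ug_us_w\mathsf U$ with $g_u\in\mathsf M$. Indeed, $\mathsf T^2f=\sum_{u\in\mathsf U}\Av_{\mathsf U}s_wus_wfA^{-2}$. The term $u=1$ gives $f$, the terms just described give $b\mathsf Tf$, and the rest vanish by cuspidality. The operator $b$ is a scalar by Schur's lemma, and it is real because $\mathsf T$ is self-adjoint. It does not change when $(\sigma,A)$ is replaced by $(\sigma\xi_w,\xi_w(s_w)A)$.

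Now let $\tilde\pi^0=\cInd\,\tilde\tau$ be self-dual. Choose an operator $A_w^0$ on $\tilde\tau$ satisfying (\ref{A}), and let $b_w$ be the coefficient for $(\tilde\tau\otimes\tau_w^0,A_w^0\otimes1)$. Define real numbers $r_w$, which may be negative, and a scalar $\delta_0$ by
$$b_w=q^{dr_w/2}-q^{-dr_w/2},\qquad \delta_0=\tilde\tau(\zeta)(A_y^0A_z^0)^{-1}.$$
Both $A_y^0A_z^0$ and $\tilde\tau(\zeta)$ are scalars with square $\tilde\tau(\epsilon_y\epsilon_z)$. Hence $\delta_0=\pm1$.

\begin{prop}\label{points}
We have $s(\mathcal L_i(\tilde\pi^0),\pi)=\frac12|r_y+\delta_0r_z|$.
\end{prop}

Section \ref{calc} is devoted to the proof.

\begin{proof}[Proof of Theorem \ref{main}, given Proposition \ref{points}]
Apply the proposition also to the representation $\pi_i^0$ of $G_i$, with base field $E$ and the null stratum. There $m=m_w=0$, so $\mu$, $\xi_w$ and the beta-extensions are trivial. The numbers $r_y,r_z,\delta_0$ are the same as for $\pi$. This proves (i).

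Each $\mathcal L_i$ is injective \cite[(6.2.4)]{BK}. Their images are disjoint, because distinct blocks of $\theta$ give distinct endo-classes \cite{BHS,KSS}. By (i) and (R3), the right side of (ii) is a subset of $\Jord(\pi)$ of total dimension $\sum_i[E_i:F]\hat N_i=\hat N$, where $\hat N_i$ refers to $G_i$. By (R2), it is all of $\Jord(\pi)$.
\end{proof}

\subsection{Examples of liftings of characters}\label{chars}

The ambiguity in \cite{LS} arises when $d=1$ and the involution is trivial on $k$. In this case (\ref{quad}) can be written out. Conjugating by $s_w$ if necessary, we may assume that $\mathsf U$ fixes $\ee_1$. An element $u$ sends $a_w\ff_1$ to $a_w\ff_1+v+Y\ee_1$, with $v\in\mathsf V_w$ and $Y\in k$. In the orthogonal case $2\epsilon Y=-\mathsf h_w(v,v)$, and in the symplectic case $Y$ is arbitrary. The element $u$ contributes exactly when $Y\neq0$, and then
$$g_u=(Y^{-1},g_{v,Y}),\qquad g_{v,Y}(x)=x+\epsilon\epsilon_wY^{-1}\mathsf h_w(x,v)v.$$
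With $n_w=\dim\mathsf V_w$, this gives
\begin{equation}\label{sums}
b_wA_w^0=\begin{cases}
\displaystyle q^{-n_w/2}\sum_{\mathsf h_w(v,v)\ne0}\tilde\tau(-2\epsilon\mathsf h_w(v,v))\,\tau^0_w(R_v)&\text{if $\mathsf G_w$ is orthogonal,}\\[3ex]
\displaystyle q^{-(n_w+1)/2}\sum_{v}\sum_{Y\neq0}\tilde\tau(Y)\,\tau^0_w(g_{v,Y})&\text{if $\mathsf G_w$ is symplectic.}
\end{cases}
\end{equation}
So the correct twist is determined by the character of $\tau$ on reflections and transvections.

For instance, take case (R) with $n_y=1$ and $n_z=0$, and let $\tilde\tau$ be unramified. With $A_w^0=1$ we get $r_y=\tau_y^0(-1)$, $r_z=1$ and $\delta_0=\tilde\tau(\varpi)$. The reducibility point is $1$ exactly when $\tilde\tau(\varpi)=\tau_y^0(-1)$.

\section{Main calculations}\label{calc}

\subsection{Properties of a quadratic form}

Let $(v_j)$ be an $F$-basis of $V$, and let $(v_j')$ satisfy $h(v_j,v'_{l})=\delta_{jl}$. On the $E$-space $\Hom_F(V,E)$ put
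$$\langle x,x'\rangle=\sum_jx(v_j)\overline{x'(v_j')},\qquad Dx=\beta_ix-x\circ\beta.$$
The form $\langle\,,\rangle$ is $\epsilon$-Hermitian and independent of the basis. The operator $D$ is skew-adjoint, with kernel $\Hom_E(V_i,E)$. Therefore
$$H(x,x')=\langle Dx,x'\rangle$$
is a non-degenerate $(-\epsilon)$-Hermitian form on the $m$-dimensional $E$-space $\mathcal X=\Hom_F(V,E)/\ker D$. For $a\in E^\times$ with $\bar a=-\epsilon a$, let $\Gamma(a)$ be the Weil index of
\begin{equation}\label{form}
x\mapsto\psi\big(-\epsilon\tr_{E/F}(aH(x,x))\big).
\end{equation}

\begin{lem}\label{disc}
The determinant of $H$ is $\mathfrak D$, modulo elements $c\bar c$ with $c\in E^\times$. Consequently:
\begin{itemize}
\item in cases (U) and (R), $\Gamma(a)=\mathfrak n_E^m\chi_E((-2\epsilon a)^m\mathfrak D)$;
\item in case (S), $\Gamma(ca)=\mu(c)\Gamma(a)$ for $c\in F^\times$.
\end{itemize}
\end{lem}
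\begin{proof}
Since $\beta$ is semisimple, $\Hom_F(V,E)$ is the orthogonal sum of the kernel and the image of $D$. The determinant of $D$ on its image is the value of $P_\beta(T)/(T-\beta_i)^n$ at $\beta_i$. The form $\langle\,,\rangle$ has determinant $(\det h)^{-1}$.

Let $(c_l)$ and $(c_l^\vee)$ be trace-dual bases of $E/F$, and let $(u_j)$ and $(u_j')$ be $h_i$-dual bases of $V_i$. Then $(c_lu_j)$ and $(\overline{c_l^\vee}u_j')$ are $h$-dual. Since $\sum_lc_lc_l^\vee=1$, we get $\langle x,x'\rangle=\sum_jx(u_j)\overline{x'(u_j')}$ on $\ker D$. This form has determinant $(\det h_i)^{-1}$, and the first assertion follows.

The other two are the standard formulas for the Weil index of a Hermitian form and of an even-dimensional quadratic form \cite{W}. In case (S), note that $\det h$ and $\det h_o$ are squares.
\end{proof}

In case (R) we therefore have $\mu(c)=\Gamma(ca_y)$ for skew $c$. Since $\Gamma(\varpi a_y)^2=\chi_E(\varpi^2)^m$, the formulas for $\mu$ do define a tame character.

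Next, let $\Psi=\exp(2\pi\sqrt{-1}\,\mathbf b/p)$ be a non-degenerate bicharacter of a finite $\mathbb F_p$-space $\mathfrak W$. It need not be symmetric. Put
$$\mathfrak n(\Psi)=\Big(\frac{\det\mathbf b}p\Big)\Big(\Big(\frac2p\Big)g_p\Big)^{\dim\mathfrak W},\qquad g_p=p^{-1/2}\sum_{x\in\mathbb F_p}\exp(2\pi\sqrt{-1}\,x^2/p).$$
This is multiplicative in orthogonal sums. If $\Psi$ is symmetric, it is the normalized Gauss sum of $x\mapsto\Psi(x,x/2)$. If $\Psi$ is alternating, it is $\iota(\#\mathfrak W)$.

\begin{lem}\label{fourier}
The matrix $(\#\mathfrak W)^{-1/2}(\Psi(x,x'))_{x,x'\in\mathfrak W}$ has determinant $\mathfrak n(\Psi)^{-\#\mathfrak W}$.
\end{lem}
\begin{proof}
Permute the columns by the matrix of $\mathbf b$. By Zolotarev's lemma, this permutation has signature $(\frac{\det\mathbf b}p)$. The result is a tensor power of the standard Fourier matrix of size $p$. By Vandermonde's formula, that matrix has determinant $\sqrt{-1}^{\,p(p-1)/2}$. Finally, $\sqrt{-1}^{\,-(p-1)/2}=(\frac2p)g_p$ by Gauss's evaluation of $g_p$.
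\end{proof}

\subsection{The intertwining operator as a Fourier transform}

Let $\kappa_w$ be the primary beta-extension of $\eta_w$, and $\kappa_w^\circ$ its subspace of $(J_w^1\cap U_w)$-fixed vectors. Let $U_w^-$ be the radical opposite to $U_w$, and put
$$\mathfrak W_w=(J_w^1\cap U_w^-)/(H_w^1\cap U_w^-),\qquad \Psi_w(x,x')=\theta_w([s_wx's_w^{-1},x]).$$
By (F2), $\Psi_w$ is non-degenerate, $\kappa_w^\circ$ affords $\tilde\eta\otimes\eta$, and
\begin{equation}\label{schr}
\kappa_w=\bigoplus_{x\in\mathfrak W_w}x\kappa_w^\circ\cong\mathbb C[\mathfrak W_w]\otimes\kappa_w^\circ.
\end{equation}
For $g\in J_M$, let $\varsigma_w(g)$ be the signature of conjugation by $g$ on $\mathfrak W_w$. Define an operator on $\kappa_w^\circ$ by
$$B_w=(\#\mathfrak W_w)^{1/2}\Av_{J^1_w\cap U_w}\,\kappa_w(s_w).$$

\begin{lem}\label{vertex}
\begin{enumerate}
\item[(i)] On $\kappa_w^\circ$, the group $J_w\cap U_w$ acts trivially and $J_M$ acts by $(\tilde\kappa\otimes\kappa)\varsigma_w$.
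\item[(ii)] We have $B_wg=(s_wgs_w^{-1})B_w$ for $g\in J_M$, and $\det B_w\sim\mathfrak n(\Psi_w)^{\dim\kappa_w^\circ}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The representation $\kappa_t$ in (F4) is trivial on $K_w^\pm$ and extends $\tilde\eta\otimes\eta$. So its image in $\kappa_w$ is $\kappa_w^\circ$. Hence $J_w\cap U_w$ acts trivially, and $J_M$ acts by a product of beta-extensions. In (\ref{schr}), an element $g\in J_M$ acts as a permutation of $\mathfrak W_w$ tensored with $\kappa_w^\circ(g)$. Thus
$$1\sim\det\kappa_w(g)=\varsigma_w(g)\det\kappa_w^\circ(g)^{\#\mathfrak W_w}.$$
Therefore $\kappa_w^\circ\varsigma_w$ is primary, and it equals $\tilde\kappa\otimes\kappa$ by uniqueness.

(ii) The first assertion is clear. For $v\in\kappa_w^\circ$, the vector $s_wv$ is fixed by $J_w^1\cap U_w^-$, so $s_wv=(\#\mathfrak W_w)^{-1/2}\sum_xxB_wv$. Apply $s_wx's_w^{-1}\in J^1_w\cap U_w$ to obtain
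$$s_wx'v=(\#\mathfrak W_w)^{-1/2}\sum_x\Psi_w(x,x')\,xB_wv.$$
So $\kappa_w(s_w)$ is the tensor product of the matrix in Lemma \ref{fourier} with $B_w$. Now take determinants and use $\det\kappa_w(s_w)\sim1$.
\end{proof}

\subsection{Computing the signs}

\begin{prop}\label{signs}
\begin{enumerate}
\item[(i)] The character $\varsigma_w$ is trivial on $\mathsf G_w$. On $\GL_d(k)$ we have $(\mu\circ\det)\varsigma_w=\xi_w$.
\item[(ii)] We have $\mu(\zeta)^d=\prod_{w\in\{y,z\}}\xi_w(s_w)\,\mathfrak n(\Psi_w)$.
\end{enumerate}
\end{prop}
\begin{proof}
Identify $\mathfrak W_w$ with the skew part of $\mathfrak j_w^1/\mathfrak h_w^1$ in the Lie algebra of $U_w^-$. It is the sum of a part $\mathfrak W'_w$ in the blocks involving $V$, and a part $\mathfrak W''_w$ in the block between $\tilde V$ and $\tilde V'$. These parts are $J_M$-stable, and they are orthogonal for $\Psi_w$ by (F3).

\medskip
\emph{Step 1: the part $\mathfrak W_w'$.} It is an orthogonal sum of $d$ copies of the space for $d=1$, so first let $d=1$. To $x\in\Hom_F(V,E)$ attach the map $\hat x$, zero on $V^\perp$, with
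$$\hat x(v)=x(v)\,a_y\ff_1\quad(w=y),\qquad \hat x(v)=x(v)\,\ee_1\quad(w=z).$$
The corresponding Lie algebra element is $\hat x-\hat x^*$, where $*$ is the adjoint. Put $u=s_w\hat x'$. Expanding by blocks gives
$$\tr\beta[u-u^*,\hat x-\hat x^*]=S+\bar S,\qquad S=-\tr\big(\hat x^*(\beta u-u\beta)\big).$$
For both values of $w$,
$$S=-\sum_jh\big((\beta u-u\beta)v_j,\hat xv_j'\big)=-\epsilon\tr_{E/F}(a_wH(x',x)).$$
Since $\psi(\bar S)=\psi(S)$, we obtain from (F3)
\begin{equation}\label{psi}
\Psi_w(x,x')=\psi\big(-2\epsilon\tr_{E/F}(a_wH(x',x))\big).
\end{equation}

Let $L\subset\mathcal X$ be the image of $\{x:\hat x\in\mathfrak h_w^1\}$. It is an $\mathfrak o_E$-lattice. The lattices $\mathfrak h^1_w$ and $\mathfrak j^1_w$ are stable under $*$ and under multiplication by $s_w$. So by (F3), the dual $L^\perp$ for (\ref{psi}) is the image of $\{x:\hat x\in\mathfrak j_w^1\}$. They also have the same intersection with $C_0$, so
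$$\mathfrak W_w'\cong L^\perp/L\cong\mathsf X_w.$$
The form $a_wH$ reduces to a non-degenerate form on $\mathsf X_w$ with values in $\mathfrak c/\mathfrak p_E\mathfrak c$. The character $\psi\circ\tr_{E/F}$ is non-trivial on this quotient and kills skew elements. Hence $\mathfrak c$ has a generator in $\Eo$, and the reduced form is $(-\epsilon_w)$-Hermitian over $k$.

We draw three consequences, now for any $d$.
\begin{enumerate}
\item[(a)] The signature of $g\in\GL_d(k)$ on $\mathfrak W'_w$ is $\leg{\det g}^{m_w}$, and the signature of $\mathsf G_w$ is trivial. Indeed, if $\mathsf G_w$ is symplectic, it has no quadratic character. Otherwise it preserves an alternating or skew-Hermitian form on $\mathsf X_w$, so its determinants there are squares in $k$.
\item[(b)] Let $a\in a_w\mathfrak o_E^\times$ satisfy $\bar a=-\epsilon a$. A Weil index is the normalized Gauss sum over $L^\perp/L$, so $\Gamma(a)$ is the Gauss sum of (\ref{form}) over $\mathsf X_w$. In case (U) this gives $\Gamma(a)=(-1)^{m_w}$. In cases (R) and (S) it gives $\Gamma(ca)=\leg{c}^{m_w}\Gamma(a)$ for $c\in\mathfrak o_\Eo^\times$.
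\item[(c)] The part $\mathfrak W'_w$ contributes $\Gamma(a_w)^d$ to $\mathfrak n(\Psi_w)$ if $\epsilon_w=-1$, and $\iota(q^{m_w})^d$ if $\epsilon_w=1$. If $\mathsf G_w$ is orthogonal, then $m_w$ is even and $\iota(q^{m_w})=\leg{-1}^{m_w/2}$.
\end{enumerate}

\medskip
\emph{Step 2: the part $\mathfrak W''_w$.} Multiplication by $s_w$ embeds this part in $\tilde J^1/\tilde H^1$. So it vanishes in cases (S) and (O), and in case (R) by Lemma \ref{odd}.

In case (U) we have $s_w^2=1$, so $\Psi_w$ is alternating. Let $\mathsf B$ be the $(k,k)$-bimodule $\tilde J^1/\tilde H^1$ for $d=1$. Then $\mathfrak W_w''$ is the space of skew $d\times d$ matrices over $\mathsf B$, so
$$\mathfrak W_w''\cong\mathsf Y_w^d\oplus\mathsf B^{d(d-1)/2}.$$
Hence $\mathfrak W''_y$ and $\mathfrak W''_z$ together contribute $\nu^d$ to $\mathfrak n(\Psi_y)\mathfrak n(\Psi_z)$.

We claim that the signature on $\mathfrak W''_w$ is trivial. The group $\mathsf G_w$ acts trivially, so it suffices to test $\mathrm{diag}(c,1,\dots,1)$ with $c\in k^\times$. Self-duality forces $d$ to be odd in case (U) \cite[\S3]{LS}. So the $d-1$ off-diagonal entries moved by this element contribute trivially.

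There remains an operator $R$ on $\mathsf Y_w$, given by multiplying by $c^{\pm1}$ on one side and by $\bar c^{\pm1}$ on the other. It is semisimple. Each eigenvalue is a product of two Galois conjugates of $c^{\pm1}$, and so is a square in $k$. Since $s_w$ conjugates $c$ to $\bar c^{-1}$, the adjoint of $R$ for $\Psi_w$ is $R^{\sqrt q}$. Thus the isotypic components of $R$ are mutually orthogonal. On each of them $R$ generates a subfield $k'$ of $k$.
\begin{itemize}
\item If $[k:k']$ is odd, then $R$ is a square in $k'$.
\item If $[k:k']$ is even, then $R$ is self-adjoint. The component is then a symplectic $k'$-space, of even dimension.
\end{itemize}
In both cases the $\mathbb F_p$-determinant of $R$ is a square. This proves the claim.

\medskip
\emph{Step 3: comparison with $\mu$ and $\xi_w$.} Suppose that $\mathsf G_w$ is orthogonal. Then $s_w$ is the product of the reflections in the $d$ vectors $v=\ee_\alpha-a_w\ff_\alpha$, and $\mathsf h_w(v,v)=-2\epsilon$. By (c), $\xi_w(s_w)\mathfrak n(\Psi_w)=1$. The spinor norm restricts to the determinant on $\GL_d(k)$, so $\xi_w=\leg{\det}^m$ there. By (a), $\varsigma_w$ is trivial there. We now go through the cases.

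\emph{Case (O).} Here $m$ is even, and the preceding paragraph proves both assertions.

\emph{Case (R).} On units, $\mu=\leg{\cdot}^m$, which gives (i) for $y$. By (b) and Lemma \ref{disc}, $m_z\equiv m\pmod2$, which gives (i) for $z$. The product in (ii) is $\Gamma(\varpi a_y)^d=\mu(\varpi)^d$.

\emph{Case (S).} By (b) and Lemma \ref{disc}, $\mu=\leg{\cdot}^{m_w}$ on units, which gives (i). Since $\Gamma(1)\Gamma(-1)=1$, we have $\Gamma(1)\Gamma(\varpi)=\mu(-\varpi)=\mu(\zeta)$, which gives (ii).

\emph{Case (U).} An element $g\in\GL_d(k)$ has determinant $\det g/\overline{\det g}$ in $\overline{\mathcal G}_w$. Hence $\xi_w(g)=\leg{\det g}^{m_w}$, which gives (i). Since $\det s_w=(-1)^d$, we have
$$\xi_w(s_w)\,\iota(q^{m_w})^d=(-1)^{dm_w(\sqrt q+1)/2}(-1)^{dm_w(\sqrt q-1)/2}=(-1)^{dm_w}.$$
By Lemma \ref{disc}, $\Gamma(\varpi a)=(-1)^m\Gamma(a)$. So (b) gives $m_y+m_z\equiv m\pmod2$. With Step 2, the product in (ii) is $((-1)^m\nu)^d=\mu(\varpi)^d$.
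\end{proof}

\subsection{Eigenvalues of Hecke algebra elements}

We now prove Proposition \ref{points}. Put $\tilde\pi=\mathcal L_i(\tilde\pi^0)$ and $\lambda_M=\bl|_{\tilde J}\otimes\lambda$. For a smooth representation $\Pi$ of $\mathcal G$ and generic $t$, let $\mathcal M_t(\Pi)$ be the space of $J_M$-maps $\lambda_M\to\Pi$ whose image is fixed by $J_t\cap U$ and $J_t\cap U^-$. Both groups lie in the normal subgroup $\ker\theta_t$ of $J_t$. So $\lambda_M$ extends to $J_t$ trivially on them, and $\mathcal M_t$ is an exact functor. We write $\mathcal M_w$ when $J_t=K_w$.

\begin{lem}\label{move}
The map $\phi=\Av_{K_z^+}:\mathcal M_y(\Pi)\to\mathcal M_z(\Pi)$ is an isomorphism. Its inverse is $c\,\Av_{K_y^-}$, where $c=[K_z^+:K_y^+]=[K_y^-:K_z^-]$.
\end{lem}
\begin{proof}
Consider one non-generic $t\in(t_y,t_z)$, and let $\Av^\pm$ be the averages over $J_t^1\cap U^\pm=J_t\cap U^\pm$. By (\ref{cross}), the elements of $\mathcal M_{t_\pm}$ have $\theta_t$-isotypic image fixed by $J_t^1\cap U^\pm$, and $\Av^\pm$ maps $\mathcal M_{t_\mp}$ to $\mathcal M_{t_\pm}$.

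Let $v$ be a $\theta_t$-isotypic vector fixed by $J_t^1\cap U$. For $x\in J_t^1\cap U^-$ outside $H^1_t$, the group $J_t^1\cap U$ acts on $xv$ by a non-trivial character, by (F2). Hence $\Av^+\Av^-v=c_t^{-1}v$, where $c_t=[J_t^1\cap U^\pm:H_t^1\cap U^\pm]$. The same holds with the signs exchanged. Now compose over the finitely many non-generic $t$.
\end{proof}

By Lemma \ref{vertex}(i), we may write $\lambda_M=\kappa_w^\circ\otimes\sigma_w$, with
$$\sigma_w=\big(\tilde\tau(\mu\circ\det)\otimes\tau\big)\varsigma_w.$$
By Proposition \ref{signs}(i), the component of $\sigma_w$ on $\GL_d(k)\times\mathsf G_w$ is $(\tilde\tau\otimes\tau_w^0)\xi_w$. Put
$$A_w=B_w\otimes\xi_w(s_w)A_w^0,\qquad c_w=[J_w\cap U_w:H_w^1\cap U_w]=\#\mathfrak W_w\cdot\#\mathsf U,$$
and define an operator on $\mathcal M_w(\Pi)$ by
$$T_wf=c_w^{1/2}\Av_{J_w\cap U_w}\,s_wfA_w^{-1}.$$

\begin{lem}\label{relation}
We have $T_w^2=b_wT_w+1$.
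\end{lem}
\begin{proof}
The $\theta_w$-isotypic part of $\Pi$ is $\kappa_w\otimes\Sigma$, for a representation $\Sigma$ of $J_w/J_w^1$. By Lemma \ref{vertex}(i), the elements of $\mathcal M_w(\Pi)$ are the maps $j\otimes f_0$, where $j:\kappa_w^\circ\to\kappa_w$ is the inclusion and $f_0\in\Hom_{J_M}(\sigma_w,\Sigma^{\mathsf U})$. Average first over $J^1_w\cap U_w$ and then over $\mathsf U$. The definition of $B_w$ gives $T_w(j\otimes f_0)=j\otimes\mathsf Tf_0$. Here $\mathsf T$ is the operator of Section \ref{finite} for the twist of $(\tilde\tau\otimes\tau_w^0,A_w^0\otimes1)$ by $\xi_w$. The other factors of $J_w/J_w^1$ commute with it. Twisting does not change the coefficient in (\ref{quad}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{points}]
By Lemmas \ref{move} and \ref{relation}, the operator $Z=(\phi T_y\phi^{-1})T_z$ on $\mathcal M_z(\Pi)$ is invertible. Consider the chain
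$$\zeta K_z^+\zeta^{-1}\subset s_yK_z^-s_y^{-1}\subset s_yK_y^-s_y^{-1}\subset K_y^+\subset K_z^+.$$
Its successive indices are $c_z,c,c_y,c$. So the modulus character $\Delta_P$, the absolute determinant on the Lie algebra of $U$, satisfies $\Delta_P(\zeta)^{-1}=c_yc_zc^2$. The chain also shows that all the averages in $Z$ are absorbed by $\Av_{K_z^+}$. Hence
\begin{equation}\label{Z}
Zf=\Delta_P(\zeta)^{-1/2}\Av_{K_z^+}\,\zeta f\,(A_yA_z)^{-1}.
\end{equation}

The Jacquet map $\mathcal M_z(\Pi)\to\Hom_{J_M}(\lambda_M,\Pi_U)$ is injective. Indeed, the groups $\zeta^{-l}K_z^+\zeta^l$ exhaust $U$. So if $f$ maps to zero, then $\Av_{K_z^+}\zeta^lf=0$ for large $l$. By (\ref{Z}) this says $Z^lf=0$, and hence $f=0$.

Let $s=s(\tilde\pi,\pi)$, which exists by (R1). The functions supported on $PK_z$ show that $\mathcal M_z(I(s,\tilde\pi,\pi))\ne0$. Choose an irreducible subquotient $\Pi$ with $\mathcal M_z(\Pi)\neq0$. The Jacquet module of $I(s,\tilde\pi,\pi)$ has length two, and each irreducible subquotient has a non-zero Jacquet module. As $I(s,\tilde\pi,\pi)$ is reducible, we get
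$$\Pi_U\cong\Delta_P^{1/2}\,\tilde\pi|\det|^{\pm s}\otimes\pi$$
for one choice of sign. This representation contains $\lambda_M$ once, so $\mathcal M_z(\Pi)$ is a line. By (\ref{Z}), the operator $Z$ acts on it by $\delta q^{\mp ds}$, where
$$\delta=(\bl(\zeta)\otimes1)(A_yA_z)^{-1}.$$

We compute $\delta$. Both $B_yB_z$ and $\bk(\zeta)\otimes1$ intertwine $\tilde\eta\otimes\eta$ with its conjugate by $\zeta$. So $B_yB_z=u\,(\bk(\zeta)\otimes1)$ for a scalar $u$. Take determinants. Since $\bk$ is primary and the dimension is a power of $p$, Lemma \ref{vertex}(ii) gives $u\sim\mathfrak n(\Psi_y)\mathfrak n(\Psi_z)$. By Proposition \ref{signs}(ii),
$$\delta=\delta_0\,\mu(\zeta)^d\big(u\,\xi_y(s_y)\xi_z(s_z)\big)^{-1}\sim\delta_0.$$

On the other hand, $T_w$ acts by $q^{dr_w/2}$ or $-q^{-dr_w/2}$, by Lemma \ref{relation}. Therefore
$$\delta q^{\mp ds}\in\big\{q^{d(r_y+r_z)/2},\ q^{-d(r_y+r_z)/2},\ -q^{d(r_y-r_z)/2},\ -q^{-d(r_y-r_z)/2}\big\}.$$
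So $\delta$ is real. As $p$ is odd, $\delta\sim\delta_0$ now forces $\delta=\delta_0$. Comparing signs and absolute values gives $s=\frac12|r_y+\delta_0r_z|$.
\end{proof}

\section{Examples}

\subsection{Blocks of dimension one}

\begin{proof}[Proof of Theorem \ref{toral}]
Take $a_y=a=h_i(v,v)$, where $v$ is the basis vector of $V_i$. Then $\mathsf V_y=kv$ with $\mathsf h_y(v,v)=1$, and $\mathsf V_z=0$. Also $m=N-1$ and $\mathfrak D=aP_\beta'(\beta_i)/\det h$. By Section \ref{chars}, $\Jord(\pi_i^0)=\{(\tilde\tau,1)\}$, where $\tilde\tau$ is unramified and
$$\tilde\tau(\varpi)=\tau_{i,y}(-1)\,\iota(q^{m_y})\leg{-2\epsilon}^m.$$

By Lemma \ref{odd}, $\bk$ is a character. It is primary and self-dual, so it is trivial on all $c\in E^\times$ with $\bar c=\pm c$. A skew element $c$ has odd valuation, so $\bl_i(c)=\tilde\tau(\varpi)\mu(c)$. This is (\ref{closed}), with $\tau_{i,y}(-1)\iota(q^{m_y})$ in place of the sign of $\tr\lambda(\omega_i)$. It remains to show that $\tr\kappa(\omega_i)$ has sign $\iota(q^{m_y})$.

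The $(-1)$-eigenspace of $\omega_i$ on $J^1/H^1$ is isomorphic to the part of $\mathfrak j^1_y/\mathfrak h^1_y$ in $\Hom_F(V_i^\perp,V_i)$. The $E$-linear map $v\mapsto\ee_1$ matches the filtrations at $t_y$. By Lemma \ref{odd}, the block $\Hom_F(V_i,V_i)$ contributes nothing. So this eigenspace is isomorphic to $\mathsf X_y$.

Accordingly, $\kappa(\omega_i)$ is a sign times $1\otimes\mathcal P$, where $\mathcal P$ is the operator $f(x)\mapsto f(-x)$ on functions on a Lagrangian of that eigenspace. The operator $\mathcal P$ has trace $1$ and determinant $\iota(q^{m_y})$. Since $\det\kappa(\omega_i)=1$ and all dimensions are odd, the sign is $\iota(q^{m_y})$.

Finally, suppose $\beta_i\ne0$. It has odd valuation in $E$, so the non-abelian Gauss sum of \cite{Bu} has a single term:
$$\varepsilon(\tfrac12,\tilde\pi_i,\psi)=\bl_i(2\beta_i)^{-1}\psi(\tr_{E/F}2\beta_i).$$
The last factor is $1$, because $\beta_i$ is skew.
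\end{proof}

\subsection{Comparison with the results of Tam and Oi}

Let $\pi$ be epipelagic, and suppose that $G$ is not unramified unitary. Every block $i\neq o$ is then as in Theorem \ref{toral}, and $\lambda$ is a character. So (\ref{closed}) evaluates in closed form the quantity which \cite[Theorem 1.1]{T} expresses through a Gauss sum. If $G$ is unramified unitary, then $m=N-1$, $m_y=0$ and $\nu=1$. We recover the sign $(-1)^{N-1}$ found in \cite{T}.

Take a simple supercuspidal representation of $\mathrm{Sp}_{2l}$, and assume $p\nmid l$ to shorten the computation. We may take $P_\beta'(\beta)=2l\beta^{2l-1}$. We have $\mathfrak n_E=\leg l\mathfrak n_\psi$, where $\mathfrak n_\psi$ is the normalized quadratic Gauss sum of $k$. Then (\ref{closed}) gives
$$\bl((2\beta)^{-1})=\lambda(-1)\leg{-1}\mathfrak n_\psi,$$
in agreement with \cite{Oi1,BHS2,T}.

For symplectic $G$ with $V_o=0$, the index $o$ contributes the character $(\,\cdot\,,(-1)^{N/2}\det\beta)_F$. Suppose that $\pi$ is epipelagic with $r$ non-zero blocks, all totally ramified. The value of this character at a uniformizer $\varpi_F$ is
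$$\leg{-1}^{N/2+r}\prod_{i\neq o}\leg{\varpi_F\det\beta_i}.$$
The first factor is absent from the formula printed in \cite[Theorem 1.1]{T}. It is needed for the parameter to have determinant one, since $\tilde\pi_i$ has central character $\chi_{E_i}|_{F^\times}=(\,\cdot\,,(-1)^{[E_i:F]/2}\det\beta_i)_F$.

\subsection{Two ramified blocks in $\mathrm{Sp}_4$}

Let $G=\mathrm{Sp}_4(F)$ and $\beta=\beta_1\oplus\beta_2$, where each $d_j=\beta_j^2\in F$ has odd negative valuation. The parameter has two two-dimensional components, each of the same parity as its self-dual unramified twist. This is the situation in which the central character does not resolve the ambiguity \cite{BHS2}. By Theorems \ref{main} and \ref{toral}, the lift is $\tilde\pi_1\times\tilde\pi_2\times(\,\cdot\,,d_1d_2)_F$, and the twists are fixed by
\begin{align*}
\varepsilon(\tfrac12,\tilde\pi_1,\psi)&=\sgn(\tr\lambda(\omega_1))\,\mathfrak n_{E_1}^{-1}\,(d_1,d_2-d_1)_F,\\
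\varepsilon(\tfrac12,\tilde\pi_2,\psi)&=\sgn(\tr\lambda(\omega_2))\,\mathfrak n_{E_2}^{-1}\,(d_2,d_1-d_2)_F.
\end{align*}
The product of the two Hilbert symbols is $(d_1,d_2)_F$. The root number of the third component is $\mathfrak n_{E_1}\mathfrak n_{E_2}(d_1,d_2)_F$. Since $\omega_2=-\omega_1$, the root number of the lift is $\lambda(-1)$. This agrees with Lapid's formula for the central character \cite{La}, which was not used in the proof.

\end{document}
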